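\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cnj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\tH}{\tilde{H}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\End}{End}

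\title[Positivity of refined BPS invariants]{Positivity of the refined BPS invariants of plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
G\"ottsche and Shende extracted classes $\widetilde N^i$ from the Hilbert schemes of points of a plane curve singularity, and conjectured that they are polynomials with nonnegative coefficients in the class of the affine line. We prove this for the Hodge--Deligne polynomials of the $\widetilde N^i$, for every reduced plane curve singularity and every $i$. The method adapts an idea of Qu and Xin, who deduce positivity from a recursion in creation operators. We obtain such a recursion for a symmetric function that counts ideals over a finite field. It shows that this function is $e$-positive in the variables $(q-1)(1-t)$ and $qt$. As a corollary, the same positivity holds for nested Hilbert schemes.
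\end{abstract}

\maketitle

\section{Introduction}
The BPS invariants of a singular curve are obtained from its Hilbert schemes of points by a change of variables. The change of variables involves signs, so the positivity of these invariants is not visible from their definition.

Let $\Gamma$ be a reduced germ of a complex plane curve, with $b$ branches and delta invariant $\delta$. Let $\Gamma^{[l]}$ be the variety of ideals of colength $l$ in its local ring, and let $\LL$ be the class of the affine line in the Grothendieck ring of varieties. Following G\"ottsche and Shende \cite{GS}, the \emph{refined BPS invariants} $\widetilde N^i_\Gamma$ are defined by
\begin{equation}\label{e-bps}
t^{-\delta}(1-t)^b\sum_{l\geq 0}[\Gamma^{[l]}]\,t^l=\sum_{i=0}^{\delta}\widetilde N^i_\Gamma\left(\frac{t}{(1-t)(1-\LL t)}\right)^{i-\delta}.
\end{equation}
For a complete curve with planar singularities, the corresponding series is the product of the series \eqref{e-bps} over the singular points. Shende \cite{Sh} proved that the Euler characteristic of $\widetilde N^i_\Gamma$ is the multiplicity of the locus of cogenus $i$ in a versal deformation of $\Gamma$. In particular it is positive. The subject of this paper is the following refinement.

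\begin{cnj}\cite[Introduction]{GS}\label{c-GS}
For every $\Gamma$ and every $i$, we have $\widetilde N^i_\Gamma\in\N[\LL]$.
\end{cnj}

G\"ottsche and Shende gave a formula for the simple singularities. They also checked the conjecture by computer for $x^m=y^n$ with $m<12$ and $n<20$ coprime, using the cell decomposition in \cite{ORS}. Kivinen and Tsai \cite{KTs} proved that point counts of compactified Jacobians of planar curves are polynomials with nonnegative coefficients. This concerns the last invariant $\widetilde N^\delta_\Gamma$. Quot schemes and lattice counts on singular curves are studied further in the recent preprints \cite{HJO,Ob,Ob2}. We do not use them, and we know of no earlier result on the signs of the coefficients of all the $\widetilde N^i_\Gamma$ for a general germ.

Our approach comes from work on the operator $\nabla$. Let $C_a$ be the Hall--Littlewood creation operators of Haglund, Morse and Zabrocki \cite{HMZ}. Qu and Xin found the following recursion.

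\begin{thm}\cite{QX}
For $k\geq 1$ and $l\geq 0$,
$$(-1)^{k}m_{2^{k}1^{l}}=\binom{k+l}{k}e_{2k+l}+q\sum_{i=1}^{k}\sum_{j=0}^{l}\binom{i-1+j}{i-1}C_{2i+j}\big((-1)^{k-i}m_{2^{k-i}1^{l-j}}\big).$$
\end{thm}

The coefficients are nonnegative, so iteration writes $(-1)^km_{2^k1^l}$ positively in building blocks whose images under $\nabla$ are known to be positive. We use the same idea for curves, but the notion of positivity has to change. Already a node gives the polynomial $q+t-qt$, so we cannot ask for positivity in $q$ and $t$. The variables suited to \eqref{e-bps} are
$$u=(q-1)(1-t),\qquad p=qt.$$
We call a symmetric function \emph{$(u,p)$-positive} if its coefficients in the basis $\{e_\lambda\}$ lie in $\N[u,p]$. The operators $D_a$, which are two-parameter relatives of the $C_a$, preserve this property. So do the elements $e_k^{(m,n)}$ of the elliptic Hall algebra, which are positive sums of words in the $D_a$.

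The remaining notation is explained in Section 2. To a germ $\Gamma$ over $\F_Q$ in coordinates $x,y$ and the axis $L=\{x=0\}$, we attach a symmetric function $f_{\Gamma,L}$ that counts ideals with flags. Here $q=1/(Qt)$. Our main result is the following.

\begin{thm}\label{t-main}
Let $\Gamma$ be a split germ over $\F_Q$ that contains neither coordinate axis, and let $Q>\mult\Gamma+1$. Then $f_{\Gamma,L}=U_\Gamma\cdot 1$, where $U_\emptyset=1$ and
\begin{equation}\label{e-rec}
U_\Gamma=\sigma\tau(U_{\Gamma_\infty})\,\Big(\prod_{o\neq 0,\infty}g_o\Big)^{(1,1)}\,\tau(U_{\Gamma_0}).
\end{equation}
Here the $\Gamma_o$ are the germs of the strict transform of $\Gamma$ after one blow-up, $g_o=e_1$ if $\Gamma$ is smooth, and $g_o=U_{\Gamma_o}\cdot 1$ otherwise. The function $U_\Gamma\cdot1$ is $(u,p)$-positive.
\end{thm}

\begin{cor}\label{c-main}
For every reduced germ $\Gamma$ of a complex plane curve and every $i$, the Hodge--Deligne polynomial of $\widetilde N^i_\Gamma$ is a polynomial in that of $\LL$, with nonnegative integer coefficients.
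\end{cor}

Thus Conjecture \ref{c-GS} is true for Hodge--Deligne polynomials, and hence for weight polynomials and $\chi_{-y}$-genera. It is true in the Grothendieck ring whenever $\widetilde N^i_\Gamma\in\Z[\LL]$. We do not prove that the class itself always lies in $\Z[\LL]$. This is the only part of the conjecture that is left.

The theorem also applies to the nested Hilbert schemes of \cite{ORS}. Let $\Gamma^{[l,m]}$ be the set of pairs of ideals $I\supset J\supset (x,y)I$ such that $I$ has colength $l$ and $\dim I/J=m$.

\begin{cor}\label{c-nested}
Under the hypotheses of Theorem \ref{t-main},
$$q^\delta(1-t)^b\sum_{l,m\geq0}\#\Gamma^{[l,m]}\,Q^{\binom m2}a^mt^l\in\N[u,p,1+a].$$
\end{cor}

\begin{exa}
For the tacnode $y^2=x^4$, the recursion gives $U_\Gamma=(e_1^{(2,1)})^2$. Therefore
$$f_{\Gamma,L}=(D_1D_0+pD_2D_{-1})e_1=(1+u)e_1^2+(u+u^2+up)e_2 .$$
Setting $e_1=e_2=1$ gives $u^2+(2+p)u+1$. The invariant $\widetilde N^i_\Gamma$ corresponds to $\LL^i$ times the coefficient of $u^{\delta-i}$ at $p=\LL^{-1}$. We find $1$, $2\LL+1$ and $\LL^2$ for $i=0,1,2$.
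\end{exa}

Several ingredients have antecedents. That Hilbert schemes should be counted by the elliptic Hall algebra is predicted in \cite{ORS,CD,KTs}, and the flag count we use appears in \cite{KTr}. We prove the required formula from scratch, since we know no reference for it. Induction by blow-ups with auxiliary curves goes back to Maulik's theorem on Euler characteristics \cite{Ma}. The descent in Section 4.1 is modelled on DeBacker's homogeneity argument \cite{DB} and Mellit's sweeping procedure \cite{Me}. The kernel in Lemma \ref{l-pos} is the one in the Tesler matrix formulas of Gorsky and Negu\c t \cite{GN}.

Section 2 contains the definitions and the symmetric function identities that we need. In Section 3 we treat smooth branches, and show that adding one acts by an operator $D_k$. In Section 4 we show that blowing down acts by $\nabla$, and we prove the main theorem and its corollaries.

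\section{Definitions}
Our notation for symmetric functions follows \cite{Mac,GHT}.

\subsection{Basic Definitions}
Let $\Lambda=\bigoplus\Lambda_n$ be the ring of symmetric functions over $\mathbb{Q}(q,t)$, with its involution $\omega$. Put $\Omega=\sum_{n\geq0}h_n$ and $M=(1-q)(1-t)=-u$. Inside plethystic brackets, the letters $q,t,p,Q,z,w$ are treated as monomials, and so is $\epsilon=-1$. Let $\ev$ be the algebra map with $\ev(e_k)=1$ for all $k$. On $\Lambda_n$ it is the Hall scalar product with $e_n$.

For a partition $\mu$, let $B_\mu$ be the sum, and $T_\mu$ the product, of the monomials $q^{i}t^{j}$ over the cells $(i,j)$ of $\mu$, the corner being $(0,0)$. The modified Macdonald polynomials $\tH_\mu$ satisfy $\nabla\tH_\mu=T_\mu\tH_\mu$ and $\ev\tH_\mu=T_\mu$. They form an orthogonal basis for the $*$-scalar product.

\begin{dfn}
For $a\in\Z$, define the operator $D_a$ by
$$\omega D_a\omega\, g=g[X-M/z]\,\Omega[zX]\Big|_{z^a}.$$
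\end{dfn}

Whenever we count over $\F_Q$, we put $q=1/(Qt)$, so that $p=1/Q$, and we take coefficients in $\mathbb{Q}((t))$. No monomial $q^it^j\neq q^0t^0$ becomes $1$. Hence the $*$-scalar product remains nondegenerate, the $\tH_\mu$ remain a basis, and $\nabla$ remains invertible.

\begin{dfn}
Let $W$ be a finite dimensional $\F_Q$-vector space with an endomorphism. The \textbf{flag function} $F_W$ is the symmetric function in which the coefficient of $x_1^{\alpha_1}\cdots x_k^{\alpha_k}$ is the number of flags of invariant subspaces with successive quotients of dimensions $\alpha_1,\dots,\alpha_k$.
\end{dfn}

A \textbf{germ} is a reduced curve $\Gamma=\{\varphi=0\}$ with $\varphi\in S=\F_Q[[x,y]]$. We allow $\Gamma=\emptyset$. It is \textbf{split} if all its infinitely near points are rational. Write $R=S/(\varphi)$, $L=\{x=0\}$ and $L'=\{y=0\}$, and denote intersection numbers by a dot.

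\begin{dfn}
Let $\Gamma$ be a split germ that does not contain $L$. Define
$$\cF_{\Gamma,L}=\sum_{I}t^{\dim R/I}F_{I/xI},\qquad f_{\Gamma,L}=q^{\delta}(1-t)^{b}\,\omega\cF_{\Gamma,L},$$
where $I$ runs over the ideals of finite colength in $R$, and $y$ acts on $I/xI$.
\end{dfn}

These functions have degree $\Gamma\cdot L$ and depend only on the pair $(\Gamma,L)$. We have $f_{\emptyset,L}=1$, and $f_{\Gamma,L}=e_{\Gamma\cdot L}$ if $\Gamma$ is smooth. The series
\begin{equation}\label{e-P}
P(\Gamma):=\ev f_{\Gamma,L}=q^\delta(1-t)^b\sum_I t^{\dim R/I}
\end{equation}
does not depend on $L$.

Blow up the origin, and let $E$ be the exceptional curve. For $o\in E$, let $\Gamma_o$ be the germ at $o$ of the strict transform. Let $0$ and $\infty$ be the points of $E$ on the strict transforms of $L'$ and $L$. At each point we take coordinates in which $E$ is the first axis, that is, it plays the role of $L$. At $0$ these are $(x,y/x)$, and at $\infty$ they are $(y,x/y)$. At any other point we take a second axis that is not tangent to $\Gamma_o$. The product in \eqref{e-rec} runs over the points $o\neq0,\infty$ with $\Gamma_o\neq\emptyset$.

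\subsection{Some Basic Symmetric Function Identities}
The function $F_W$ is multiplicative over generalized eigenspaces. By its definition,
\begin{equation}\label{e-add}
F_W[X+Y]=\sum_{V\subset W}F_V[X]F_{W/V}[Y],\qquad F_W[z]=z^{\dim W},
\end{equation}
where $V$ runs over the invariant subspaces. For a nilpotent endomorphism of Jordan type $\nu$, the function $F_W=F_\nu$ is a modified Hall--Littlewood polynomial \cite[Chapter III]{Mac}. Jing's formula \cite{Ji} then gives
\begin{equation}\label{e-jing}
F_{(a,\nu)}=Q^{|\nu|}\,F_\nu[X-(1-p)/z]\,\Omega[zX]\Big|_{z^a}\qquad (a\geq\nu_1).
\end{equation}
Up to a scalar, the operator on the right is $C_a$ with parameter $Q$.

For coprime $m,n\geq0$ and $g\in\Lambda$, let $g^{(m,n)}$ be the element $g[-MX^{m,n}]$ of the elliptic Hall algebra, in the conventions of \cite{BHMPS}. The map $g\mapsto g^{(m,n)}$ is an algebra map. Let $\cE$ be the subalgebra generated by all these elements.

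\begin{prop}\cite{BS,SV,Ne,Ne2}; see also \cite{BHMPS,BHMPS2}.\label{p-eha}
\begin{enumerate}
\item The algebra $\cE$ is generated by the elements $g^{(1,0)}$ and $g^{(0,1)}$. It has an anti-automorphism $\sigma$ and an endomorphism $\tau$ with
$$\sigma(g^{(m,n)})=g^{(n,m)},\qquad \tau(g^{(m,n)})=g^{(m+n,n)}.$$
\item The algebra $\cE$ acts on $\Lambda$. The element $g^{(0,1)}$ acts as multiplication by $g$, we have $g^{(1,0)}\tH_\mu=(\omega g)[1-MB_\mu]\,\tH_\mu$, and $\tau(U)$ acts as $\nabla U\nabla^{-1}$.
\item Let $m,k\geq1$, $l=km$ and $d_i=\lceil in/m\rceil-\lceil (i-1)n/m\rceil$. Then $e_k^{(m,n)}$ acts as
$$\sum_{r_1,\dots,r_{l-1}\geq0}p^{r_1+\cdots+r_{l-1}}D_{d_1+r_1}D_{d_2-r_1+r_2}\cdots D_{d_l-r_{l-1}}.$$
In particular $e_1^{(1,n)}$ acts as $D_n$.
\end{enumerate}
\end{prop}

For reasons of degree, only finitely many terms in (3) act nontrivially on a given function.

\begin{prop}\cite{GHT}
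For $g\in\Lambda$ and partitions $\lambda,\mu$,
\begin{gather}
\big\langle (\nabla g)[X+\epsilon],\tH_\mu[X+1]\big\rangle_*=g[MB_\mu-1],\label{e-ght}\\
(-1)^{|\lambda|}T_\mu\,\tH_\lambda[MB_\mu-1]=(-1)^{|\mu|}T_\lambda\,\tH_\mu[MB_\lambda-1].\label{e-dual}
\end{gather}
\end{prop}

Identity \eqref{e-dual} is the top degree part of Macdonald--Koornwinder duality.

Let $\cE_+$ be the $\N[u,p]$-span of all products of the elements $e_k^{(m,n)}$ with $m,n\geq1$. It is stable under $\sigma$ and $\tau$.

\begin{lem}\label{l-pos}
The operators $D_a$ and the elements of $\cE_+$ preserve $(u,p)$-positivity.
\end{lem}
\begin{proof}
Since $(1-qw)(1-tw)=(1-w)(1-pw)-uw$, we have
$$\sum_{j\geq0}\kappa_jw^j:=\Omega[-Mw]=\frac{(1-w)(1-pw)}{(1-qw)(1-tw)}=\sum_{i\geq0}\left(\frac{uw}{(1-w)(1-pw)}\right)^i.$$
Hence $\kappa_j\in\N[u,p]$. The addition formula for $h_k[X-M/z]$ gives
$$D_ae_\lambda=\sum_{j_1,j_2,\ldots\geq0}e_{a+j_1+j_2+\cdots}\prod_i\kappa_{j_i}e_{\lambda_i-j_i},$$
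where $e_k=0$ for $k<0$. The claim for $\cE_+$ now follows from Proposition \ref{p-eha}(3).
\end{proof}

\begin{lem}\label{l-swap}
For $U\in\cE$ and $g\in\Lambda$,
\begin{align}
\ev(U\cdot1)&=\ev(\sigma(U)\cdot1),\label{e-swap}\\
\ev\nabla\big(g\,(U\cdot1)\big)&=\ev\big(\sigma\tau(U)\cdot\nabla g\big).\label{e-vertex}
\end{align}
\end{lem}
\begin{proof}
Put $\{g,h\}=\ev(g^{(1,0)}h)$. Then $\{\tH_\lambda,\tH_\mu\}$ is the left side of \eqref{e-dual}, so this form is symmetric. The identity $\{g,Uh\}=\{\sigma(U)g,h\}$ is clear when $U$ is of the form $f^{(1,0)}$. By symmetry it holds when $U=f^{(0,1)}$, and so it holds on $\cE$. Taking $g=h=1$ gives \eqref{e-swap}. For \eqref{e-vertex}, apply \eqref{e-swap} to $g^{(1,1)}\tau(U)$, and note that $g^{(1,1)}\cdot1=\nabla g$.
\end{proof}

\begin{dfn}
A sequence $\bk=(k_1,\dots,k_m)$ is \textbf{$n$-sparse} if $k_i>n+k_1+\cdots+k_{i-1}$ for all $i$. Put $A_\bk=e_1^{(1,k_m)}\cdots e_1^{(1,k_1)}$ and
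$$\theta_\bk=\sigma(A_\bk)\cdot1=\nabla^{k_1}e_1\nabla^{k_2-k_1}e_1\cdots\nabla^{k_m-k_{m-1}}e_1.$$
We write $\bk-1$ for $(k_1-1,\dots,k_m-1)$.
\end{dfn}

If $\bk$ is $(n+1)$-sparse, then $\bk-1$ is $n$-sparse. We also have $\tau\sigma(A_{\bk-1})=\sigma(A_\bk)$ and $\nabla\theta_{\bk-1}=\theta_\bk$.

\begin{lem}\label{l-sep}
Let $n_0\geq0$. The following statements hold, also when $q=1/(Qt)$.
\begin{enumerate}
\item The $\theta_\bk$ with $\bk$ of length $m$ and $n_0$-sparse span $\Lambda_m$.
\item Let $n\geq 1$ and $g\in\Lambda_n$. If $\ev(A_\bk g)=0$ for all $n_0$-sparse $\bk$ of length less than $n$, then $g=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On each $\Lambda_i$, every integer power of $\nabla$ is a linear combination of arbitrarily high powers. Apply this to the factors of $\nabla^{j_1}e_1\cdots\nabla^{j_m}e_1$ from left to right. We see that the span $\mathcal S$ of the $n_0$-sparse $\theta_\bk$ of all lengths contains every such word. So $\mathcal S$ contains $1$ and is stable under $e_1$ and $D_1=\nabla e_1\nabla^{-1}$. Since $[D_k,e_1]=uD_{k+1}$, it is stable under all $D_k$ with $k\geq1$. Writing $g[X+M/z]=\sum_i g_iz^{-i}$, we have $h_kg=\sum_{i\geq0}\omega D_{k+i}\omega\,g_i$. Induction on the degree now gives $\mathcal S=\Lambda$.

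(2) By \eqref{e-swap} we have $\ev(A_\bk g)=\ev(g^{(1,0)}\theta_\bk)$. By (1) we may replace $\theta_\bk$ by any $\tH_\mu$ with $|\mu|<n$. This gives $g[MB_\mu-1]=0$ for all such $\mu$. The corresponding $\tH_\mu[X+1]$ span the functions of degree less than $n$. So by \eqref{e-ght}, the function $(\nabla g)[X+\epsilon]$ has no terms of degree less than $n$. Its term of degree $n-j$ is $\pm h_j^\perp\nabla g$. Hence $\nabla g$ is orthogonal to every $h_\lambda$, and $g=0$.
\end{proof}

\section{The case of smooth branches}
This section is devoted to the following recursion and its consequences.

\begin{thm}\label{t-branch}
Let $\Gamma$ be a split germ that does not contain $L$, and let $\Sigma=\{x=y^k\}$ with $k>\Gamma\cdot L$. Then
$$f_{\Gamma\cup\Sigma,L}=D_kf_{\Gamma,L}.$$
\end{thm}

We keep the notation $n=\Gamma\cdot L$ and $\cF=\cF_{\Gamma,L}$. For an ideal $I$ of $R$, let $W=I/xI$, let $\pi\colon W\to R/xR=\F_Q[y]/(y^n)$ be the natural map, and let $W_0=\ker\pi$.

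\begin{lem}\label{l-rot}
We have
$$\sum_It^{\dim R/I}\sum_{V\subset W_0}F_V[Y]\,F_{W/V}[X]=\cF[X+tY].$$
\end{lem}
\begin{proof}
The invariant subspaces of $W_0=(I\cap xR)/xI$ are the spaces $V=xI'/xI$, where $I'$ is an ideal of $R$ with $xI'\subset I\subset I'$. Then $W/V=I/xI'$ is an invariant subspace of $I'/xI'$, with quotient isomorphic to $V$. Also $\dim R/I=\dim R/I'+\dim V$. Sum first over $I$ for fixed $I'$, and use \eqref{e-add}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-branch}]
Put $\psi=x-y^k$. Since $y^n\in xR$ and $k>n$, the element $\psi$ is $x$ times a unit in $R$. In particular $\Gamma\cdot\Sigma=n$, so adding $\Sigma$ increases $\delta$ by $n$ and $b$ by $1$.

We first describe the ideals of $\Gamma\cup\Sigma$. Let $J\subset S$ be an ideal of finite colength that contains $\varphi\psi$. Put $\hat I=(J:\psi)$, which contains $\varphi$, and define $j\geq0$ by $J+(\psi)=(\psi,y^j)$. Then $J=\psi\hat I+(h)$, where $h\in\hat I$ satisfies $h\equiv y^j \pmod \psi$ and is unique modulo $\psi\hat I$. Every such triple $(\hat I,j,h)$ occurs, and $\dim S/J=\dim S/\hat I+j$. Let $I=\hat I/(\varphi)$. The class of $h$ modulo $\psi\hat I$ is determined by its image $\xi$ in $I/\psi I=W$, and every $\xi$ with $\pi(\xi)=y^j$ occurs. So the ideals of $\Gamma\cup\Sigma$ correspond to the triples
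$$(I,j,\xi),\qquad j\geq0,\quad \xi\in W,\quad \pi(\xi)=y^j.$$

The module $\bar J=J/(\varphi\psi)$ is an extension of $S/(\psi)$ by $I$. The quotient $\bar J/x\bar J$ is obtained from $W$ by adjoining a generator $h$ with $y^kh=-\xi$. Let $d$ be the dimension of the submodule $\langle\xi\rangle$ generated by $\xi$. Then $h$ generates a Jordan block of size $k+d$. This block is a direct summand, because $y^{k+d}$ kills $\bar J/x\bar J$, and its complement is isomorphic to $W/\langle\xi\rangle$. Define
$$G[X;w]=\sum_{I,j,\xi}t^{\dim R/I+j}\,w^{d}\,F_{W/\langle\xi\rangle}[X].$$
Equation \eqref{e-jing} gives
\begin{equation}\label{e-G}
\cF_{\Gamma\cup\Sigma,L}=Q^n\,G[X-(1-p)/z;\,p/z]\,\Omega[zX]\Big|_{z^k}.
\end{equation}

It remains to compute $G$. For an invariant subspace $U\subset W$, put $U_0=U\cap W_0$. Then $y^j\in\pi(U)$ exactly when $j\geq n-\dim U/U_0$, and in that case $y^j$ has $Q^{\dim U_0}$ preimages in $U$. By \eqref{e-add},
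\begin{align*}
G[X+w;w]&=\sum_It^{\dim R/I}\sum_{U\subset W}w^{\dim U}F_{W/U}[X]\sum_{\substack{j\geq0,\ \xi\in U\\ \pi(\xi)=y^j}}t^j\\
&=\frac{t^n}{1-t}\sum_It^{\dim R/I}\sum_{U\subset W}(Qw)^{\dim U_0}(w/t)^{\dim U/U_0}F_{W/U}[X].
\end{align*}
Again by \eqref{e-add},
$$(Qw)^{\dim U_0}(w/t)^{\dim U/U_0}=\sum_{V\subset U_0}F_V[Qw-w/t]\,(w/t)^{\dim U/V}.$$
We substitute this and sum over $U\supset V$. The result is
\begin{align*}
G[X+w;w]&=\frac{t^n}{1-t}\sum_It^{\dim R/I}\sum_{V\subset W_0}F_V[Qw-w/t]\,F_{W/V}[X+w/t]\\
(\text{by Lemma \ref{l-rot}})\quad&=\frac{t^n}{1-t}\,\cF[X+w/t+Qtw-w].
\end{align*}
Hence $G[X;p/z]=\frac{t^n}{1-t}\cF[X+(q+t-2p)/z]$. Since $(q+t-2p)-(1-p)=-M$, equation \eqref{e-G} becomes
$$\cF_{\Gamma\cup\Sigma,L}=\frac{q^{-n}}{1-t}\,\cF[X-M/z]\,\Omega[zX]\Big|_{z^k}.$$
Multiplying by $q^{\delta+n}(1-t)^{b+1}$ and applying $\omega$ gives the theorem.
\end{proof}

Let $\Sigma_\bk$ be the union of the branches $x=y^{k_i}$, and let $\Sigma'_\bk$ be the union of the branches $y=x^{k_i}$. Adding the branches of $\Sigma_\bk$ one at a time gives the following.

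\begin{cor}\label{c-test}
If $\bk$ is $(\Gamma\cdot L)$-sparse, then $P(\Gamma\cup\Sigma_\bk)=\ev(A_\bk f_{\Gamma,L})$.
\end{cor}

By Lemma \ref{l-sep}(2), these series determine $f_{\Gamma,L}$. Since $P$ does not depend on coordinates, we are free to compute them in another projection.

\begin{prop}\label{p-chain}
If $\bk$ has length $m$ and is $m$-sparse, then $f_{\Sigma'_\bk,L}=\theta_\bk$.
\end{prop}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $\bl$ be $m$-sparse of length less than $m$. Apply Corollary \ref{c-test} twice, the second time with $x$ and $y$ exchanged. Then
$$\ev(A_\bl f_{\Sigma'_\bk,L})=P(\Sigma'_\bk\cup\Sigma_\bl)=\ev(A_\bk f_{\Sigma_\bl,L'})=\ev(A_\bk\theta_\bl)=\ev(A_\bl\theta_\bk).$$
The third equality is the induction hypothesis, and the fourth is \eqref{e-swap}. Now apply Lemma \ref{l-sep}(2).
\end{proof}

\section{Proof of the Main Theorem}
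We first determine the effect of a blow-down, and then prove the main theorem.

\subsection{The blow-down operator}
We need a lemma from linear algebra. Let $W=\bigoplus_{i\in\Z/e}W_i$ be a finite dimensional graded space over $\F_Q$, and let $G=\prod GL(W_i)$. Consider pairs $(\gamma,v)$, where $\gamma\in\End(W)$ has degree $1$ and $v\in W_0$.

Assign real weights $\bb$ to the vectors of a homogeneous basis, and let $W^s$ be the span of the vectors of weight at least $s$. The $G$-translates of $(W^s)_{s\in\R}$ are the \textbf{flags of type $\bb$}. For $c\in\R$, let $\Phi_{\bb,c}(\gamma,v)$ be the number of flags of type $\bb$ such that $v\in W^0$ and $\gamma W^s\subset W^{s+c}$ for all $s$.

\begin{lem}\label{l-span}
The functions $\Phi_{\bb,1}$ span, over $\mathbb{Q}$, the $G$-invariant functions on the set of pairs $(\gamma,v)$ with $\gamma$ nilpotent. If $e=1$, integer weights suffice.
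\end{lem}

The case $e=1$ is known from the theory of the enhanced nilpotent cone \cite{AH,Tr}.

\begin{proof}
Fix $(\gamma,v)$ with $\gamma$ nilpotent. A flag determines the linear space $Y$ of pairs that satisfy its conditions for $c=1$. It also determines the parabolic subalgebra $\mathfrak p$ of degree $0$ maps that preserve it. We will construct a flag, of some type $\bb$, such that $(\gamma,v)\in Y$ and the map
\begin{equation}\label{e-tangent}
\mathfrak p\to Y,\qquad A\mapsto([A,\gamma],Av)
\end{equation}
is onto. Then $Y$ lies in the closure of the orbit of $(\gamma,v)$. Stabilizers in $G$ are connected, being open in affine spaces, so the rational points of an orbit form a single $G(\F_Q)$-orbit. Thus $\Phi_{\bb,1}$ is nonzero on the orbit of $(\gamma,v)$, and the other orbits in its support have smaller dimension. The lemma then follows by triangularity.

Decompose $W$ into homogeneous Jordan chains $J_i$. Let $\mathfrak z$ be the algebra of degree $0$ maps that commute with $\gamma$. The space $\mathfrak zv$ is stable under $\gamma^e$ and under the projections to the chains. So it is spanned by a final segment of the degree $0$ basis vectors of each chain.

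We give the basis vectors of $J_i$ consecutive \emph{positions} $\alpha_i,\dots,\beta_i$, congruent to their degrees modulo $e$, so that $\gamma$ raises the position by $1$. If $J_i$ meets $\mathfrak zv$, we put its first vector in $\mathfrak zv$ at position $0$. Otherwise we put its last vector at a position in $[-e,-1]$. Then $\alpha_i\leq0$ and $\beta_i\geq-e$, and $\mathfrak zv$ is spanned by the degree $0$ vectors of nonnegative position.

We claim that
\begin{equation}\label{e-stag}
\text{no two chains satisfy }\ \alpha_j\geq\alpha_i+e\ \text{ and }\ \beta_j\geq\beta_i+e .
\end{equation}
Otherwise $J_j$ contains position $0$, and $J_i$ contains position $-e$. Lowering positions by $e$ defines a map $J_j\to J_i$ that lies in $\mathfrak z$. It sends a vector of $\mathfrak zv$ to a vector outside $\mathfrak zv$, which is absurd.

Give the vector at position $s$ of $J_i$ the weight $s+\eta_i$. We take $\eta_i=0$ if $e=1$, and $\eta_i=\frac12-\varepsilon(\alpha_i+\beta_i)$ with $\varepsilon>0$ small if $e>1$. Then $(\gamma,v)\in Y$ and $W_0\cap W^0=\mathfrak zv$. We will use the following observation: if a nonzero map $J_j\to J_i$ commutes with $\gamma$ and lowers positions by $d$, then
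\begin{equation}\label{e-hom}
\alpha_j\geq\alpha_i+d\quad\text{and}\quad\beta_j\geq\beta_i+d.
\end{equation}

If such a map has degree $0$, then $d\in e\Z$, and $d\leq0$ by \eqref{e-stag}. If $d=0$, then $\eta_i\geq\eta_j$ by \eqref{e-hom}. Hence $\mathfrak z\subset\mathfrak p$, and the image of \eqref{e-tangent} contains $0\oplus(W_0\cap W^0)$.

It remains to show that $[\mathfrak p,\gamma]$ is the first summand of $Y$. Let $d\in e\Z$ satisfy $d+\eta_j-\eta_i\geq0$, so that $d\geq0$. The bracket with $\gamma$ sends the maps $J_i\to J_j$ that raise positions by $d$ to those that raise positions by $d+1$. By the trace pairing, its cokernel is dual to the space of maps $J_j\to J_i$ that commute with $\gamma$ and lower positions by $d+1$. Suppose that this space is nonzero. By \eqref{e-hom} and \eqref{e-stag} we have $d+1<e$, so $d=0$ and $e>1$. But then \eqref{e-hom} gives $\eta_j<\eta_i$, a contradiction.
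\end{proof}

\begin{prop}\label{p-blow}
Let $\Gamma$ be a split germ with no branch tangent to $L$. Then
$$f_{\Gamma,L}=\nabla\prod_{o\in E}f_{\Gamma_o,E}.$$
\end{prop}
\begin{proof}
Let $n=\Gamma\cdot L=\mult\Gamma$. We first show that the formula holds with $\nabla$ replaced by some linear operator $\mathsf B$ on $\Lambda_n$ that depends only on $n$ and $Q$.

Put $\cO=\F_Q[[x]]$, $V=R[1/x]$ and $\gamma=y/x$. Then $\gamma$ is integral over $\cO$. The ring $\tilde R=\cO[\gamma]$ is the product of the local rings of the $\Gamma_o$, and $\dim\tilde R/R=\binom n2$. For an $\cO$-lattice $\cL\subset V$, let $\deg\cL$ be its index relative to $\tilde R$, so that $\deg R=-\binom n2$.

For $\ba\in\R^n$, a \emph{filtration of type $\ba$} is a family of lattices
$$\cL_s=\bigoplus_ix^{\lceil s-a_i\rceil}\cO w_i\qquad(s\in\R),$$
where $w_1,\dots,w_n$ is some basis of $V$ over $\F_Q((x))$. For $-1\leq r\leq0$, define
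$$\Psi(\ba,r)=\sum t^{\deg\cL_0},$$
summed over the filtrations of type $\ba$ with $1\in\cL_0$ and $\gamma\cL_s\subset\cL_{s+r}$ for all $s$. Here $\cL_0$ is an $R$-module containing $R$, so the sum is a Laurent series in $t$.

Both $R$ and $\tilde R$ are of the form $\cO[z]/(\text{monic polynomial})$, so each is isomorphic to its own $\cO$-dual. Taking $\cO$-duals matches the ideals of colength $l$ with the fractional ideals that contain the ring with index $l$. It replaces $I/xI$ by its dual, which has the same flag function. Consequently:
\begin{itemize}
\item if $r=-1$, then $t^{\binom n2}\Psi(\ba,r)$ is a monomial coefficient of $\cF_{\Gamma,L}$;
\item if $r=0$, then $\Psi(\ba,r)$ is a monomial coefficient of $\prod_o\cF_{\Gamma_o,E}$.
\end{itemize}
In both cases the exponents of the monomial are the multiplicities of $\ba$ modulo $\Z$. Since $\delta(\Gamma)=\binom n2+\sum_o\delta(\Gamma_o)$ and $b$ is additive, the existence of $\mathsf B$ follows from the next claim.

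\smallskip
\emph{Claim.} Every $\Psi(\ba,r)$ is a linear combination of series $\Psi(\ba',0)$, with coefficients in $\mathbb{Q}[t,t^{-1}]$ that do not depend on $\Gamma$.
\smallskip

In the basis $(w_i)$, the conditions defining $\Psi$ read $\val\gamma_{ij}+a_i-a_j\geq r$ and $\val v_i+a_i\geq0$, where $(v_i)$ are the coordinates of $1$. So $\Psi$ is constant on each face of the hyperplane arrangement
$$a_i\in\Z,\qquad a_i-a_j\in\Z,\qquad a_i-a_j-r\in\Z$$
in $\R^n\times[-1,0]$. The closures of the faces are rational polytopes, finite in number up to translating $\ba$ by $\Z^n$. We use downward induction on the maximum of $r$ over the closure of the face.

Fix a face, and let $(\ba,r)$ be a point of its closure at which $r$ is maximal. Then $r$ is rational. The face contains the points $(\ba+\varepsilon\bb,r+\varepsilon c)$ for some $\bb$, some $c\leq0$ and all small $\varepsilon>0$.

Take a filtration counted by $\Psi(\ba,r)$. Let $W=\bigoplus_{s\in\R/\Z}\cL_s/\cL_{>s}$ be its associated graded space, where the pieces at $s$ and $s+1$ are identified by $x$. Then $\gamma$ induces a map $\bar\gamma$ of degree $r$ on $W$, and $1$ induces a vector $\bar v\in W_0$. A filtration of type $\ba+\varepsilon\bb$ is the same as a filtration of type $\ba$ together with a flag of type $\bb$ in $W$. Comparing the conditions, we obtain for any $\bb$ and $c$
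\begin{equation}\label{e-wall}
\Psi(\ba+\varepsilon\bb,r+\varepsilon c)=t^{-\#\{i\,:\,a_i\in\Z,\ b_i<0\}}\sum t^{\deg\cL_0}\,\Phi_{\bb,c}(\bar\gamma,\bar v),
\end{equation}
where the sum is over the filtrations counted by $\Psi(\ba,r)$. Here $\Phi_{\bb,c}$ is defined as before, for the grading by $\R/\Z$. The space $W$ splits over the cosets of the finite cyclic group generated by $r$. Lemma \ref{l-span} applies to each summand, with $v=0$ for the cosets that do not contain $0$, and hence it applies to $W$.

Suppose that $r<0$. The powers of $\gamma$ are bounded, because $\gamma$ is integral, so $\bar\gamma$ is nilpotent. By Lemma \ref{l-span}, we may replace $\Phi_{\bb,c}$ in \eqref{e-wall} by a fixed linear combination of functions $\Phi_{\bb',1}$. This expresses the left side through series $\Psi(\ba+\varepsilon\bb',r+\varepsilon)$, to which the induction hypothesis applies.

Suppose that $r=0$. Now $\bar\gamma$ lies in $\mathfrak l=\bigoplus_s\End(W_s)$ and need not be nilpotent. Each flag contributes to $\Phi_{\bb,c}$ the indicator function of a subspace of $\mathfrak l\oplus W_0$. Since $c\leq0$, the first summand of this subspace contains a parabolic subalgebra, so its annihilator under the trace pairing consists of nilpotent elements. The Fourier transform of $\Phi_{\bb,c}$ is therefore an invariant function supported on pairs of a nilpotent element and a covector. By Lemma \ref{l-span} for $W^*$ and $e=1$, it is a combination of functions $\Phi_{\bb',1}$ with integer weights. For integer weights, the subspace attached to a flag is the sum of a nilradical and a member of the flag. Its annihilator is the sum of the corresponding parabolic subalgebra and a member of the dual flag. Transforming back, we see that $\Phi_{\bb,c}$ is a rational combination of functions $\Phi_{\bb'',0}$. By \eqref{e-wall}, this proves the claim.

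\smallskip
To identify $\mathsf B$, take $\Gamma=\Sigma'_\bk$, where $\bk$ has length $n$ and is $(n+1)$-sparse. The strict transform is $\Sigma'_{\bk-1}$, so Proposition \ref{p-chain} gives $\mathsf B\theta_{\bk-1}=\theta_\bk=\nabla\theta_{\bk-1}$. These $\theta_{\bk-1}=\nabla^{-1}\theta_\bk$ span $\Lambda_n$ by Lemma \ref{l-sep}(1). Hence $\mathsf B=\nabla$.
\end{proof}

\subsection{The proof}
We prove Theorem \ref{t-main} in a stronger form that is suited to induction. The theorem is the case $m=0$.

\begin{thm}
Let $\Gamma$ be a split germ that contains neither coordinate axis, and let $Q>\mult\Gamma+1$. Then \eqref{e-rec} defines an element $U_\Gamma\in\cE_+$, which raises degrees by $\Gamma\cdot L$. For every $m\geq0$ there is an $n_0$ such that
$$f_{\Gamma\cup\Sigma'_\bl,L}=U_\Gamma\,\theta_\bl$$
for all $n_0$-sparse $\bl$ of length $m$.
\end{thm}
\begin{proof}
We use induction on $\delta(\Gamma)+\Gamma\cdot L+\Gamma\cdot L'$. The case $\Gamma=\emptyset$ is Proposition \ref{p-chain}. Let $n=\mult\Gamma\geq1$. Then
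$$\sum_o\delta(\Gamma_o)=\delta(\Gamma)-\binom n2,\qquad \sum_o\Gamma_o\cdot E=n.$$
Moreover, $\Gamma_0$ and $\Gamma_\infty$ meet their second axes with multiplicities $\Gamma\cdot L'-n$ and $\Gamma\cdot L-n$. So the induction hypothesis applies to $\Gamma_0$ and $\Gamma_\infty$.

For $o\neq0,\infty$, the bound on $Q$ provides a rational second axis that is not tangent to $\Gamma_o$. It meets $\Gamma_o$ with multiplicity at most $n$. So the induction hypothesis applies to $\Gamma_o$ when $n\geq2$. When $n=1$, the germ $\Gamma_o$ is smooth and transversal to $E$. In both cases $f_{\Gamma_o,E}=g_o$.

By Lemma \ref{l-pos}, the product $g=\prod_{o\neq0,\infty}g_o$ is $(u,p)$-positive, so $g^{(1,1)}\in\cE_+$. Since $\cE_+$ is stable under $\sigma$ and $\tau$, we get $U_\Gamma\in\cE_+$. The same induction shows that $U_\Gamma$ has bidegree $(\Gamma\cdot L',\Gamma\cdot L)$, where $e_k^{(i,j)}$ has bidegree $(ki,kj)$. So it raises degrees by $\Gamma\cdot L$.

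Let $\bl$ be sufficiently sparse of length $m$, and let $\bk$ be sufficiently sparse of length less than $\Gamma\cdot L+m$. The germ $\Gamma^+=\Sigma_\bk\cup\Gamma\cup\Sigma'_\bl$ has at most $n+2$ tangent lines, so some rational line is not tangent to it. We compute $P(\Gamma^+)$ with respect to this line, using Proposition \ref{p-blow}. The strict transform of $\Gamma^+$ is $\Gamma_0\cup\Sigma'_{\bl-1}$ at $0$, and it is $\Gamma_\infty\cup\Sigma'_{\bk-1}$ at $\infty$, in the coordinates chosen at these points. Therefore
\begin{align*}
\ev\big(A_\bk f_{\Gamma\cup\Sigma'_\bl,L}\big)&=P(\Gamma^+)&&\text{(Corollary \ref{c-test})}\\
&=\ev\nabla\big((U_{\Gamma_\infty}\theta_{\bk-1})\;g\;(U_{\Gamma_0}\theta_{\bl-1})\big)&&\text{(induction)}\\
&=\ev\Big(\sigma\tau\big(U_{\Gamma_\infty}\sigma(A_{\bk-1})\big)\cdot\nabla\big(g\,U_{\Gamma_0}\theta_{\bl-1}\big)\Big)&&\text{(by \eqref{e-vertex})}\\
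&=\ev\big(A_\bk\,\sigma\tau(U_{\Gamma_\infty})\,g^{(1,1)}\,\tau(U_{\Gamma_0})\,\theta_\bl\big)\\
&=\ev(A_\bk U_\Gamma\theta_\bl).
\end{align*}
Both $f_{\Gamma\cup\Sigma'_\bl,L}$ and $U_\Gamma\theta_\bl$ have degree $\Gamma\cdot L+m$. They are equal by Lemma \ref{l-sep}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
By finite determinacy, we may assume that $\Gamma$ is defined by a polynomial. Choose coordinates such that neither axis lies in $\Gamma$. The recursion \eqref{e-rec} involves finitely many infinitely near points and auxiliary axes. Its result depends only on the multiplicities of the strict transforms at these points, and on which points lie on which axes.

Choose a finitely generated subring $A\subset\mathbb{C}$ over which $\Gamma$ and these points and axes are defined. After inverting finitely many elements of $A$, we may assume the following. For every homomorphism $A\to\F_Q$, we have $Q>\mult\Gamma+1$, and the specialized germ is reduced and split, with the same multiplicities and incidences. In particular it has the same $\delta$ and $b$.

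By Theorem \ref{t-main} and \eqref{e-P}, a single polynomial $\mathcal P(u,p)=\ev(U_\Gamma\cdot1)\in\N[u,p]$ satisfies
$$t^{-\delta}(1-t)^b\sum_l\#\Gamma^{[l]}(\F_Q)\,t^l=Q^\delta\,\mathcal P\left(\frac{(1-t)(1-Qt)}{Qt},\frac1Q\right)$$
for all these specializations. Each $\#\Gamma^{[l]}(\F_Q)$ is thus a fixed Laurent polynomial in $Q$. It takes integer values for infinitely many $Q$, so it is a polynomial. By Katz's theorem \cite{Ka}, the displayed identity also holds for Hodge--Deligne polynomials, with $Q$ replaced by $\LL$. Comparing with \eqref{e-bps}, the Hodge--Deligne polynomial of $\widetilde N^i_\Gamma$ is
$$\LL^{i}\;\mathcal P(u,\LL^{-1})\Big|_{u^{\delta-i}}.$$
Its coefficients are nonnegative integers. It has no negative powers of $\LL$, since it is a Hodge--Deligne polynomial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-nested}]
Let $W$ carry a nilpotent endomorphism. By \eqref{e-add}, $F_W[-z]$ is $z^{\dim W}$ times the M\"obius function of the lattice of invariant subspaces of $W$. So it equals $(-z)^mQ^{\binom m2}$ if $W$ has dimension $m$ and the endomorphism is zero, and it vanishes otherwise. Using \eqref{e-add} once more, we get
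$$\cF_{\Gamma,L}[1-z]=\sum_{l,m}\#\Gamma^{[l,m]}\,Q^{\binom m2}(-z)^mt^l.$$
By Theorem \ref{t-main}, $q^\delta(1-t)^b\cF_{\Gamma,L}=\sum_\lambda c_\lambda h_\lambda$ with $c_\lambda\in\N[u,p]$. Finally, $h_\lambda[1-z]=(1-z)^{l(\lambda)}$, and we put $z=-a$.
\end{proof}

\end{document}
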